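# A proof of the Ideal Generation Conjecture for general points in projective space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $I$ be the ideal of $r$ general points of $\mathbb P^n$ over an algebraically closed field of any characteristic. We prove that $I_d\otimes R_1\to I_{d+1}$ has maximal rank for all $n$, all $r$ and all $d\ge2$. This is the Ideal Generation Conjecture of Geramita and Orecchia. The proof uses no computer calculation.

## 1. Introduction

Let $\Bbbk$ be algebraically closed and $R=\Bbbk[x_0,\dots,x_n]$. For a finite set $Z\subset\mathbb P^n$, the cokernel of
$$\mu_d:I(Z)_d\otimes R_1\longrightarrow I(Z)_{d+1}$$
counts the minimal generators of $I(Z)$ of degree $d+1$. The Ideal Generation Conjecture [GO, GGR] asserts that $\mu_d$ has maximal rank when $Z$ is general.

Only $d\ge2$ is at issue. A general set of $r\ge n+1$ points has $I(Z)_1=0$. For $r\le n$ the points may be taken to be coordinate points, whose ideal is explicit, although $\mu_1$ need not have maximal rank.

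### Previous results

The conjecture is known in the following cases:

- $n=2$ (Geramita–Maroscia [GM], Geramita–Gregory–Roberts [GGR]), $n=3$ (Ballico [Ba]) and $n=4$ (Walter [Wa]).
- $r>6^{n^3\log n}$ (Hirschowitz–Simpson [HS]).
- Special values such as $n+1\le r\le n+4$ (see [EP]), and the range $n+1\le r\le 1+n+n^2/4$, where generic points are Koszul (Conca–Trung–Valla [CTV]).
- Finitely many further cases with $n\le10$, by computer (Gesmundo–Kayser–Telen [GKT]).

The recent paper [GKT] lists the conjecture as a long-standing open problem, known for $n\le4$ or $r$ large. An earlier note of Maingi [Ma] asserts a maximal rank statement for twists of $\Omega_{\mathbb P^n}$. I have not been able to examine its argument and do not use it. Lorenzini's stronger Minimal Resolution Conjecture [Lo] is false in general [EP, EPSW].

### Results

Put
$$\rho=\rho(n,d)=\frac d{d+1}\binom{n+d}{d}.$$

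**Theorem 1.** *Let $n\ge1$ and $d\ge2$, and let $Z$ be a set of $r$ general points of $\mathbb P^n$. Then*
$$\dim\ker\mu_d=\max\{0,\;n(\rho-r)\}.$$
*The map $\mu_d$ is surjective if $r\le\rho$ and injective if $r\ge\rho$.*

Equivalently, $H^0(\Omega_{\mathbb P^n}(d+1))\to H^0(\Omega_{\mathbb P^n}(d+1)|_Z)$ has maximal rank.

**Corollary 2.** *Let $Z$ be a set of $r\ge n+1$ general points. Define $d\ge2$ by $\binom{n+d-1}{n}\le r<\binom{n+d}{n}$, and put $m=\binom{n+d}{n}-r$.*

(a) *$I(Z)$ is minimally generated by $m$ forms of degree $d$ and $\max\{0,\binom{n+d}{d+1}-nm\}$ forms of degree $d+1$.*

(b) *$I(Z)$ is generated by quadrics if and only if $r\le(n+1)(n+2)/3$.*

(c) *If $r\ge\rho(n,d)$, the Minimal Resolution Conjecture holds for $Z$. The graded Betti numbers of $R/I(Z)$ are $\beta_{0,0}=1$, $\beta_{1,d}=m$,*
$$\beta_{i,d+i}=\binom{n+d}{d+i}\binom{d+i-1}{d}-m\binom ni\qquad(1\le i\le n),$$
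*and zero otherwise.*

### Method

A related argument appears in Harbourne's treatment of seven fat points in the plane [Ha]. Using Mumford's restriction sequence [Mu], he subtracts a divisor on which the restricted multiplication map has no kernel, which leaves the kernel unchanged. He also finds that the failures of maximal rank are accounted for by certain rational curves, each contributing exactly one dimension to the cokernel.

We use the first idea in $\mathbb P^n$, subtracting a hyperplane. The obstacle to an exact induction is that each point imposes $n$ conditions on linear syzygies, which leaves a remainder modulo $n$. We absorb it by introducing obstructing rational curves on purpose. A line through $d+1$ of the points contributes one dimension to the cokernel, so a remainder $j$ is absorbed by $j$ concurrent lines. The statement with lines is stable under the induction.

The induction step (§4) also uses the differential Horace method for vector bundles of Hirschowitz and Simpson ([HS], see also [La]). The lines make the limiting conditions explicit, so we give the argument directly.

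The induction cannot start at $d=1$, because linear forms have Koszul syzygies. We treat $d=2$ separately (§3) by splitting the variables into blocks of three. This is inspired by Brambilla and Ottaviani's proof of the cubic case of the Alexander–Hirschowitz theorem [BO].

## 2. Linear syzygies and stars

We represent points by vectors. For a closed set $Y\subset\mathbb P^n$, put
$$K_d(Y)=\Big\{\sigma(x;\xi)=\sum_{i=0}^n f_i(x)\,\xi_i\ :\ f_i\in I(Y)_d,\ \ \sigma(x;x)=0\Big\}.$$
This is the kernel of $I(Y)_d\otimes R_1\to R_{d+1}$. We have
$$\dim K_d(\emptyset)=(n+1)\binom{n+d}{d}-\binom{n+d+1}{d+1}=n\rho.\tag{1}$$
We say that $\sigma\in K_d(\emptyset)$ *vanishes at* $p$ if $\sigma(p;\cdot)=0$. Since $\sigma(p;p)=0$, this amounts to $n$ linear equations. To *restrict* $\sigma$ to a linear subspace means to restrict both $x$ and $\xi$.

We use four elementary facts.

**(F1)** Suppose a homogeneous linear system depends algebraically on a parameter in an irreducible variety. Then the dimension of its solution space is minimal on a dense open set. So, to show that finitely many such systems have only the zero solution for general parameters, we may test each at its own, possibly degenerate, parameter value.

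**(F2)** On a space $L$ of forms of a given degree, $s$ general points impose $\min(s,\dim L)$ conditions. If $\varphi:L\to Q$ is onto and $\dim L-s\ge\dim Q$, then the forms in $L$ vanishing at $s$ general points still map onto $Q$. This follows by applying the first assertion to $\ker\varphi$.

**(F3)** If $\sigma\in K_d(\emptyset)$ vanishes at $d$ distinct points of a line, its restriction to that line is zero. Indeed, in coordinates on the line, the restriction is $\phi(x)(x_0\xi_1-x_1\xi_0)$ with $\deg\phi=d-1$.

**(F4)** If $\sigma\in K_d(\emptyset)$ restricts to zero on $H=\{x_n=0\}$, then
$$\sigma=\sum_{i<n}g_i(x)\,(x_n\xi_i-x_i\xi_n),\qquad g_i\in R_{d-1}.$$
Indeed, $f_i=x_ng_i$ for $i<n$, and $\sigma(x;x)=0$ determines $f_n$. Such a $\sigma$ vanishes at a point outside $H$ if and only if all the $g_i$ do. It vanishes at a point of $H$ if and only if $\sum_{i<n}x_ig_i$ does.

For $0\le j\le n$, a *$j$-star* is a union of $j$ lines that pass through a common point, the *centre*, and span a $\mathbb P^j$. A $0$-star is a point. Every $j$-star is projectively equivalent to the union of the lines $\langle e_0,e_i\rangle$, $1\le i\le j$. The restrictions of forms of degree $d$ to this standard star have the basis
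$$x_0^d,\qquad x_0^{d-a}x_i^a\quad(1\le i\le j,\ 1\le a\le d).\tag{2}$$
Thus a $j$-star imposes $1+jd$ conditions in degree $d$. They are the same as those imposed by its centre together with $d$ further points on each line.

**Definition.** For $0\le j\le n$ and $m\ge0$, let $T(n,d,j,m)$ be the following statement: the integer
$$s=\binom{n+d}{d}-1-jd-m$$
is nonnegative, and the union $Y$ of a $j$-star and $s$ general points of $\mathbb P^n$ has $K_d(Y)=0$.

By (F2), such a $Y$ has $\dim I(Y)_d=m$.

**Lemma 3.** *$T(n,d,j,m)$ implies $T(n,d,j_1,m_1)$ for $0\le j_1\le j$ and $0\le m_1\le m$.*

*Proof.* Keep the centre and $j_1$ lines. Replace each other line by $d$ of its noncentral points, add $m-m_1$ points, and apply (F1). ∎

**Lemma 4.** *Write $\binom{n+d}{d+1}=nm+j$ with $0\le j<n$. Then $T(n,d,j,m)$ implies Theorem 1 for this $n$ and $d$ and all $r$.*

*Proof.* Replace the star by its centre $p$ and $d$ further points on each line. This gives a set $Z_0$ of
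$$r_0=\binom{n+d}{d}-m=\rho+\frac jn$$
points with $K_d(Z_0)=0$. Hence $K_d(Z)=0$ for $r\ge r_0$ general points.

The map $\sigma\mapsto\sigma(p;\cdot)$ is injective on $K_d(Z_0\setminus\{p\})$. By (F3), each linear form in its image vanishes on the $(j+1)$-dimensional vector space spanned by the star. Therefore
$$\dim K_d(Z_0\setminus\{p\})\le n-j=n\rho-n(r_0-1).$$
By (1), the $n(r_0-1)$ equations imposed by these points are independent. The same then holds for every subset of the points. By (F1), $\dim K_d(Z)=n(\rho-r)$ for $r\le r_0-1$ general points. Since $r_0=\lceil\rho\rceil$, this proves the formula for the kernel.

For $r\le\rho$, equation (1) now gives
$$\operatorname{rank}\mu_d=(n+1)\Big(\binom{n+d}{d}-r\Big)-n(\rho-r)=\binom{n+d+1}{d+1}-r=\dim I(Z)_{d+1}.\qquad∎$$

## 3. Quadrics

**Proposition 5.** *Let $n\ge1$ and $m=\lfloor(n+1)(n+2)/6\rfloor$. Put $j=n/3$ if $3\mid n$, and $j=0$ otherwise. Then $T(n,2,j,m)$ holds.*

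These are the values of $m$ and $j$ that occur in Lemma 4 for $d=2$.

*Proof.* Write $n+1=c+3h$ with $c\in\{2,3,4\}$ and $h\ge0$. Decompose
$$\Bbbk^{n+1}=E_0\oplus E_1\oplus\dots\oplus E_h,\qquad \dim E_0=c,\quad\dim E_i=3\ \ (i\ge1).$$
Let $Y$ be the union of the following sets.

- For each $i$, a set $Y_i\subset\mathbb P(E_i)$. It consists of two general points if $\dim E_i=2$, and of four general points if $\dim E_i=3$. If $\dim E_i=4$, it consists of four general points and a general line $\lambda=\langle p,p'\rangle$.
- For each $i<l$, a set $Y_{il}$ of $2\dim E_i$ general points of $\mathbb P(E_i\oplus E_l)$, with one exception. If $\dim E_i=4$, one of these points has the form $\tau_lp+w$, where $w$ is the fourth point of $Y_l$ and $\tau_l$ is a general scalar.

The vectors and scalars involved range over an affine space, so (F1) applies.

Count $\lambda$ as three points, one of which is $p$. For $c=2,3,4$ respectively, $Y$ then has
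$$3h^2+5h+2,\qquad 3h^2+7h+4,\qquad 3h^2+9h+7$$
points. In each case this number is $\binom{n+2}{2}-m$. If $c=4$, then $\lambda$ and the $h$ lines $\langle p,w\rangle$ form a star with $h+1=n/3$ lines, each containing three of the points. By (F1), it therefore suffices to prove $K_2(Y)=0$.

Let $\sigma\in K_2(Y)$. Decompose it into multihomogeneous components according to the blocks $E_i$, counting degrees in $x$ and $\xi$ together. Each component vanishes when $\xi=x$, and involves one, two or three blocks. We eliminate these three types in turn.

### Step 1: one block

The component involving only $E_i$ is the restriction of $\sigma$ to $E_i$, and it vanishes on $Y_i$.

If $\dim E_i=2$, it is zero by (F3). If $\dim E_i=3$, it is zero because two conics without a common factor have no linear syzygy.

Let $\dim E_i=4$, with isolated points $v_1,\dots,v_4$. The plane $H=\langle v_1,v_2,v_3\rangle$ meets $Y_i$ in four points, no three collinear. So the restriction to $H$ is zero. Choose coordinates with $H=\{x_3=0\}$ and apply (F4). The linear forms $g_a$ vanish on $\lambda\cup\{v_4\}$, so $g_a=\gamma_ag$, where $g$ is the equation of the plane $\langle\lambda,v_4\rangle$. The product $g\sum_{a<3}\gamma_ax_a$ vanishes at $v_1,v_2,v_3$, while $g$ vanishes at none of them. Hence all $\gamma_a$ are zero.

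### Step 2: two blocks

Fix $i<l$ and put $b=\dim E_i$. Use variables $(z;\zeta)$ on $E_i$ and $(x;\xi)$ on $E_l$. By Step 1, the restriction of $\sigma$ to $E_i\oplus E_l$ is
$$B(z,x,\zeta)-B(z,\xi,z)+B'(x,z,\xi)-B'(x,\zeta,x)$$
for trilinear forms $B$ and $B'$. Vanishing on $Y_i$ and $Y_l$ means
$$B(v,\cdot,v)=0\ \ (v\in Y_i),\qquad B'(w,\cdot,w)=0\ \ (w\in Y_l).\tag{3}$$
We must show that (3) and vanishing on $Y_{il}$ force $B=B'=0$.

Let $v_1,v_2,\dots$ be the isolated points of $Y_i$, and let $w_1,\dots,w_4$ be the points of $Y_l$. Specialize $Y_{il}$ to the points
$$v_a+tw'_a,\qquad tv'_a+w_a\qquad(1\le a\le b).$$
Here $v'_a\in E_i$ and $w'_a\in E_l$ are free, except that $v'_4=p$ when $b=4$.

Given (3), the equations for vanishing at these points are divisible by $t$. Divide by $t$ and set $t=0$. The system splits into two:
$$B(v,\cdot,v)=0\ \ (v\in Y_i),\qquad B(v_a,w'_a,\cdot)=B(v'_a,w_a,\cdot)=0\ \ (1\le a\le b);\tag{4}$$
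$$B'(w,\cdot,w)=0\ \ (w\in Y_l),\qquad B'(w'_a,v_a,\cdot)=B'(w_a,v'_a,\cdot)=0\ \ (1\le a\le b).\tag{5}$$
By (F1), it suffices to find, for each system separately, vectors for which it has only the zero solution.

*System (5).* Let $v_a=v'_a$ $(1\le a\le b)$ be a basis of $E_i$, and take the $w_a$ and $w'_a$ general. Then $B'(x,v_a,\xi)=G(x)A(\xi)$, where $G$ is the equation of the line $\langle w_a,w'_a\rangle$ and $A$ is linear. The form $A$ must vanish at the other three points of $Y_l$, so $A=0$. Hence $B'=0$.

*System (4), $b=3$.* Apply the same argument with the two blocks exchanged.

In the remaining two cases, choose a basis $f_1,f_2,f_3$ of $E_l$ and put $B_a(z,\zeta)=B(z,f_a,\zeta)$.

*System (4), $b=2$.* Take $w_1=f_1$, $w_2=f_2$, $w'_1=w'_2=f_3$, and take the $v_a,v'_a$ general. Then $B_3(v_1,\cdot)=B_3(v_2,\cdot)=0$, so $B_3=0$. For $a=1,2$ we have $B_a=G(z)A(\zeta)$, where $G$ is the equation of $v'_a$. The form $A$ vanishes at $v_1$ and $v_2$, so it is zero.

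*System (4), $b=4$.* Let $e_1,\dots,e_4$ be a basis of $E_i$, with coordinates $z_1,\dots,z_4$. Take $p,p',v_1,v_2$ general, take $w'_1=w'_2=w_4=f_3$, and set
$$(v_3,w'_3)=(e_1,f_1),\qquad (v_4,w'_4)=(e_3,f_2),$$
$$(v'_1,w_1)=(e_2,f_1),\qquad (v'_2,w_2)=(e_4,f_2),\qquad (v'_3,w_3)=(e_2-e_4,\,f_1+f_2).$$
Then $B_3=G(z)A(\zeta)$, where $G$ is the equation of the plane $\langle p,v_1,v_2\rangle$. The form $A$ vanishes on $\lambda$, $e_1$ and $e_3$, so $B_3=0$.

The five displayed pairs give
$$B_1=z_3A_1(\zeta)+z_4C(\zeta),\qquad B_2=z_1A_2(\zeta)+z_2C(\zeta)$$
for linear forms $A_1,A_2,C$. The quadrics
$$Q_1=z_3A_1+z_4C,\qquad Q_2=z_1A_2+z_2C$$
vanish on $Y_i$. On $\lambda$ the coordinates $z_a$ are pairwise nonproportional. Thus $C|_\lambda$ is divisible by both $z_3$ and $z_1$, and so is zero. It follows that $A_1$ and $A_2$ also vanish on $\lambda$.

Moreover $A_1(e_3)=Q_1(e_3)=0$ and $A_2(e_1)=Q_2(e_1)=0$. So $A_a=\alpha_aG_a$, where $G_1,G_2$ are the equations of the planes $\langle\lambda,e_3\rangle$ and $\langle\lambda,e_1\rangle$. Now
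$$z_2Q_1-z_4Q_2=\alpha_1\,z_2z_3G_1-\alpha_2\,z_1z_4G_2$$
vanishes at $v_1$ and $v_2$. The cubics $z_2z_3G_1$ and $z_1z_4G_2$ are linearly independent and do not depend on $v_1,v_2$. By (F2), $\alpha_1=\alpha_2=0$. Then $C$ vanishes on $\lambda$, $v_1$ and $v_2$, so $C=0$. Hence $B=0$.

### Step 3: three blocks

Fix $i<l<u$ and put $b=\dim E_i$. Use variables $(z;\zeta)$, $(x;\xi)$, $(y;\eta)$ on $E_i,E_l,E_u$. The corresponding component of $\sigma$ is
$$M_1(\zeta,x,y)+M_2(z,\xi,y)+M_3(z,x,\eta),$$
where the $M_\nu$ are trilinear and $M_1+M_2+M_3=0$.

Evaluate $\sigma$ at a point in the sum of two of these blocks, with second argument in the third block. Only this component contributes, so
$$\begin{aligned}
M_3(v,w,\cdot)&=0&&(v+w\in Y_{il}),\\
M_1(\cdot,w,q)&=0&&(w+q\in Y_{lu}),\\
M_2(v,\cdot,q)&=0&&(v+q\in Y_{iu}).
\end{aligned}$$
By (F1), it suffices to find one specialization for which these equations force all the $M_\nu$ to vanish.

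Choose bases $e_1,\dots,e_b$ of $E_i$ and $f_1,f_2,f_3$ of $E_u$. Regard $M_\nu$ as the $b\times3$ matrix with entries $M_\nu(e_a,\cdot,f_s)\in E_l^*$.

A *hook* is a set of three cells $\{(a,s),(a,s'),(a',s)\}$ with $a\ne a'$ and $s\ne s'$. The $b\times3$ grid can be partitioned into $b$ hooks:

- For $b=2$, use $\{(1,1),(1,2),(2,1)\}$ and $\{(2,3),(2,2),(1,3)\}$.
- For $b=3$, use $\{(a,a),(a,a+1),(a+1,a)\}$ for $a\in\mathbb Z/3$.
- For $b=4$, use two copies of the partition for $b=2$.

Choose general linear forms $A_1,\dots,A_b,C_1,C_2,C_3$ on $E_l$, and specialize as follows:

- $Y_{il}$ consists of the points $e_a+w$, with $w$ running through a basis of $\ker A_a$, for each $a$.
- $Y_{lu}$ consists of the points $w+f_s$, with $w$ running through a basis of $\ker C_s$, for each $s$.
- $Y_{iu}$ consists of the two points $e_a+(f_s-f_{s'})$ and $(e_a-e_{a'})+f_s$ for each hook.

When $b=4$, this respects the constraint in the definition of $Y$. Take $p=e_1$ and $\tau_l=\tau_u=1$. Let the fourth point of $Y_l$ be one of the chosen basis vectors of $\ker A_1$, and let the fourth point of $Y_u$ be $f_1-f_2$.

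The equations now say that the $(a,s)$ entry of $M_3$ is a multiple of $A_a$, that the $(a,s)$ entry of $M_1$ is a multiple of $C_s$, and that the entries of $M_2$ are constant on each hook.

Since $M_2=-M_1-M_3$, its $(a,s)$ entry vanishes at the point $\{A_a=C_s=0\}$ of $\mathbb P(E_l)$. The three points belonging to a hook are not collinear, so $M_2=0$. Since $A_a$ and $C_s$ are independent, $M_1=M_3=0$.

All components of $\sigma$ vanish, so $K_2(Y)=0$. ∎

**Corollary 6.** *For $n\ge2$, $0\le j\le n$ and $0\le m\le n(n+1)/6$, the statement $T(n,2,j,m)$ holds.*

*Proof.* By Lemma 3 we may assume $j=n$. Then $s=\binom n2-m\ge0$. The quadrics containing the standard $n$-star are the quadrics in $x_1,\dots,x_n$ that vanish at the $n$ coordinate points of $\mathbb P^{n-1}$. After imposing $s$ further general points, we obtain the quadrics through $\binom{n+1}2-m$ general points of $\mathbb P^{n-1}$.

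By Proposition 5 for $n-1$ and Lemma 3, these have no linear syzygy over $\Bbbk[x_1,\dots,x_n]$. Adjoining the variable $x_0$ creates none. ∎

## 4. Subtracting a hyperplane

**Proposition 7.** *Let $n\ge2$, $d\ge3$, $0\le j\le n-1$, $0\le j'\le n-2$ and $m',m''\ge0$. Put*
$$s'=\binom{n+d-1}{d}-1-j'd-m'.$$
*Assume $T(n-1,d,j',m')$, $T(n,d-1,j,m'')$, and the following conditions:*

(i) $s'\ge j$;

(ii) $nm''+j\le\binom{n+d-1}{d}-m'+j'$;

(iii) *$j'=0$ or $m''\ge\max(d,\,j'+1)$.*

*Then $T(n,d,j,m'+m'')$ holds.*

*Proof.* Let $H=\{x_n=0\}$ and $\bar R=R/(x_n)$. Let $X'\subset H$ be the standard $j'$-star, with centre $p=e_0$ and lines $\ell_i=\langle e_0,e_i\rangle$. Let $\Gamma$ consist of $d$ distinct points of $\ell_i\setminus\{p\}$ for each $i$.

Make the following general choices, in this order.

1. Choose points $q_1,\dots,q_j\in H$ and $o\notin H$. Let $X$ be the $j$-star with centre $o$ and lines $\langle o,q_i\rangle$.
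2. Let $U$ be the union of $X$ and $\binom{n+d-1}{d-1}-1-j(d-1)-m''$ general points of $\mathbb P^n$.
3. Let $G$ be a set of $s'-j$ general points of $H$.

Put $W=I(U)_{d-1}$. Then $\dim W=m''$ and $K_{d-1}(U)=0$. Also, $U\setminus H$ is dense in $U$.

Let $p_t=e_0+te_n$ and $Y_t=U\cup\Gamma\cup G\cup\{p_t\}$. This is the union of $X$ and $\binom{n+d}{d}-1-jd-(m'+m'')$ points. By (F1), it suffices to show that $K_d(Y_t)=0$ for general $t$.

**The limiting equations.** Put $K=K_d(U\cup\Gamma\cup G)$ and let $\sigma=\sum f_i\xi_i\in K$. We have $f_0(p)=\sigma(p;p)=0$, and (F3) gives $f_i(p)=0$ for $1\le i\le j'$. So the linear equations on $K$
$$t^{-1}f_i(p_t)=0\quad(1\le i\le j'),\qquad f_i(p_t)=0\quad(j'<i\le n)$$
depend polynomially on $t$. For $t\ne0$, every element of $K_d(Y_t)$ satisfies them. By (F1), it suffices to show that they have only the zero solution at $t=0$.

Let $\sigma\in K$ be a solution at $t=0$. Then $\sigma$ vanishes at $p$, and
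$$\frac{\partial f_i}{\partial x_n}(p)=0\qquad(1\le i\le j').$$
Since $\sigma$ vanishes at $d+1$ points of each $\ell_i$, it vanishes on $X'$. Its restriction to $H$ thus vanishes on $X'$ and at the $s'$ general points $G\cup\{q_1,\dots,q_j\}$. By $T(n-1,d,j',m')$, that restriction is zero.

By (F4), $\sigma$ is given by a tuple $\mathbf g=(g_0,\dots,g_{n-1})\in W^n$. Put $F_{\mathbf g}=\big(\sum_{i<n}x_ig_i\big)|_H$. Then
$$F_{\mathbf g}|_{X'}=0,\qquad g_1(p)=\dots=g_{j'}(p)=0,\qquad F_{\mathbf g}|_G=0.\tag{6}$$
We must show that (6) forces $\mathbf g=0$. We may assume $m''\ge1$.

**Claim A.** *The map $W^n\to\bar R_d$, $\mathbf g\mapsto F_{\mathbf g}$, is injective.*

If $F_{\mathbf g}=0$, then $\sum_{i<n}x_ig_i=-x_ng_n$ for some $g_n\in R_{d-1}$. The form $g_n$ vanishes on $U\setminus H$, hence on $U$. So $\sum_{i\le n}g_i\xi_i\in K_{d-1}(U)=0$. This proves Claim A.

**Claim B.** *The following map is surjective:*
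$$\Phi:W^n\to(\bar R/I(X'))_d\oplus\Bbbk^{j'},\qquad \mathbf g\mapsto\big(F_{\mathbf g}|_{X'},\,g_1(p),\dots,g_{j'}(p)\big).$$

Consider the following surjections from $\bar R_{d-1}$:

- the map $\pi_0$ onto $\Bbbk^{j'+1}$ that records the coefficients of $x_0^{d-1}$ and of $x_0^{d-2}x_i$ for $1\le i\le j'$;
- for $1\le i\le j'$, the restriction $\pi_i$ to $\ell_i$, whose target has dimension $d$.

We first show that $W$, restricted to $H$, maps onto the target of each $\pi_i$ separately. We have
$$\dim\bar R_{d-1}-j\ \ge\ 1+(n-1)(d-1)-(n-1)=1+(n-1)(d-2).$$
This is at least $j'+1$. If $j'>0$, then $n\ge3$ and it is also at least $d$. By (F2), each $\pi_i$ is onto on the forms vanishing at $q_1,\dots,q_j$.

The cones over these forms with vertex $o$ lie in $I(X)_{d-1}$. So each $\pi_i$ is onto on $I(X)_{d-1}$. By (iii), the assumption $m''\ge1$, and (F2), each $\pi_i$ is onto on $W$.

Now use the basis (2), and consider tuples with a single nonzero entry.

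- Let $1\le i\le j'$ and take $g_i\in W$ with $g_i(p)=0$. The form $x_i$ vanishes on the other lines of $X'$, and $\pi_i$ is onto. So the image of $\Phi$ contains $(x_0^{d-a}x_i^a,0)$ for $2\le a\le d$.
- Take $g_0\in W$ arbitrary. Since $\pi_0$ is onto, we obtain $(x_0^d,0)$ and every $(x_0^{d-1}x_i,0)$, modulo the elements already found.
- For $1\le i\le j'$, take $g_i\in W$ with $g_i(p)\ne0$. This gives the last $j'$ coordinates.

This proves Claim B.

By Claim B and (ii),
$$\dim\ker\Phi=nm''-(1+j'd)-j'\le s'-j=|G|.$$
By Claim A, $\ker\Phi$ embeds in $\bar R_d$ as a space of forms that does not depend on $G$. By (F2), no nonzero member of it vanishes on $G$. Hence (6) forces $\mathbf g=0$. ∎

## 5. The induction

**Theorem 8.** *Let $d\ge3$, $n\ge1$, $0\le j\le n-1$ and $m\ge0$. If $nm+j\le\binom{n+d}{d+1}$, then $T(n,d,j,m)$ holds.*

*Proof.* We use induction on $n+d$. If $n=1$, then $m\le1$, the configuration has at least $d$ points, and (F3) applies.

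Let $n\ge2$. For the given $d$ and $k\ge 1$, put
$$w_k=\frac1{d+1}\binom{k+d}{d}=\frac1k\binom{k+d}{d+1},$$
and let
$$\delta=w_n-w_{n-1}=\frac1{d+1}\binom{n+d-1}{d-1}.$$
We have $w_1=1$, and each increment $w_k-w_{k-1}$ with $k\ge2$ is at least $d/2$. Hence
$$\delta>1,\qquad w_{n-1}\ge1+(n-2)d/2.\tag{7}$$

By Lemma 3 we may take $m=\lfloor w_n-j/n\rfloor$. Define $m'$ and $j'$ by
$$\binom{n+d-1}{d+1}=(n-1)m'+j',\qquad 0\le j'\le n-2,$$
so that $m'=\lfloor w_{n-1}\rfloor$. Put
$$m''=m-m'=\Big\lfloor\delta+\frac{j'}{n-1}-\frac jn\Big\rfloor\ \ge\ \lfloor\delta\rfloor-1\ \ge\ 0.\tag{8}$$
By induction, $T(n-1,d,j',m')$ holds. We check the other hypotheses of Proposition 7.

**Condition (i).** By (7),
$$s'\ge d\,w_{n-1}-1-(n-2)d\ge d-1+(n-2)(d^2/2-d)\ge n>j.$$

**Condition (ii).** We have
$$nm''+j\le\binom{n+d}{d+1}-nm'=\binom{n+d-1}{d}-m'+j'.$$

**The statement $T(n,d-1,j,m'')$.** By (7), $m'\ge n-1>j'$. So (ii) gives $nm''+j\le\binom{n+d-1}{d}$. For $d\ge4$ the statement therefore holds by induction.

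Let $d=3$. Then $\delta=(n+1)(n+2)/8$. The number $j'/(n-1)$ is the fractional part of $w_{n-1}$, so it is at most $3/4$. For $n\ge8$ we get
$$m''\le\delta+\tfrac34\le n(n+1)/6,$$
and Corollary 6 applies. For smaller $n$ the values are:

| $n$ | 2 | 3 | 4 | 5 | 6 | 7 |
|---|---|---|---|---|---|---|
| $w_n$ | 5/2 | 5 | 35/4 | 14 | 21 | 30 |
| $m''$ if $j=0$ | 1 | 3 | 3 | 6 | 7 | 9 |
| $m''$ if $j>0$ | 1 | 2 | 3 | 5 | 6 | 8 |
| $\lfloor n(n+1)/6\rfloor$ | 1 | 2 | 3 | 5 | 7 | 9 |

Corollary 6 applies except when $j=0$ and $n\in\{3,5\}$. In those two cases $m''\le\lfloor(n+1)(n+2)/6\rfloor$, so Proposition 5 and Lemma 3 apply.

**Condition (iii).** Assume $j'>0$, so that $n\ge3$. It suffices to show $m''\ge\max(d,n-1)$.

- *$n\ge4$ and $d\ge4$.* At $n=4$ we have $\delta=d(d+2)(d+3)/24\ge d+1$. Raising $n$ by one increases $\delta$ by $\binom{n+d-1}{d-2}/(d+1)\ge1$. So $\delta\ge\max(d+1,n)$, and (8) gives the bound.
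- *$n\ge4$ and $d=3$.* Since $w_{n-1}$ is not an integer, the table shows that $n=5$ or $n\ge9$. If $n=5$, then $m''\ge5$. If $n\ge9$, then $\delta\ge n+1$, and (8) gives the bound.
- *$n=3$.* Here $w_2=(d+2)/2$, so $d$ is odd and $j'=1$. Also $\delta=d(d+2)/6$. If $d\ge5$, then $m''\ge\lfloor\delta-\frac16\rfloor\ge d$. If $d=3$ and $j=0$, then $m''=3$.

Thus Proposition 7 gives $T(n,d,j,m)$ unless $n=d=3$ and $j\in\{1,2\}$.

In that last case $m'=m''=2$, and we apply Proposition 7 with $j'=0$ instead. The statement $T(2,3,0,2)$ holds by induction, and $T(3,2,j,2)$ holds by Corollary 6. Condition (i) reads $7\ge j$, condition (ii) reads $6+j\le8$, and (iii) holds because $j'=0$. ∎

**Proof of Theorem 1.** Apply Lemma 4, using Proposition 5 for $d=2$ and Theorem 8 for $d\ge3$. ∎

**Proof of Corollary 2.** By (F2), $I(Z)$ has initial degree $d$, and $Z$ imposes independent conditions in degree $d$. So $I(Z)$ is $(d+1)$-regular. For $i\ge1$, the only possibly nonzero Betti numbers of $R/I(Z)$ are therefore $\beta_{i,d+i-1}$ and $\beta_{i,d+i}$. Theorem 1 gives
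$$\beta_{1,d+1}=\dim\operatorname{coker}\mu_d=\max\{0,\,n(r-\rho)\}=\max\Big\{0,\,\binom{n+d}{d+1}-nm\Big\}.$$
This proves (a). Part (b) follows because $\rho(n,2)=(n+1)(n+2)/3$.

If $r\ge\rho$, then $\beta_{2,d+1}=\dim\ker\mu_d=0$. By minimality of the resolution, $\beta_{i,d+i-1}=0$ for all $i\ge2$. The remaining Betti numbers can then be read from the numerator of the Hilbert series. Let $S$ be a polynomial ring in $n$ variables, with homogeneous maximal ideal $\mathfrak m$. The numerator for $R/I(Z)$ is the numerator for $S/\mathfrak m^{d+1}$ minus $m\,t^d(1-t)^n$. Since
$$\beta_{i,d+i}(S/\mathfrak m^{d+1})=\binom{n+d}{d+i}\binom{d+i-1}{d},$$
part (c) follows. ∎
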